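\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Even}{\mathrm{Even}}
\newcommand{\Odd}{\mathrm{Odd}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\title[The critical temperature of the Potts antiferromagnet]{Long-range order in the antiferromagnetic Potts model down to the mean-field threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for each fixed $q\ge3$, the critical inverse temperature of the $q$-state Potts antiferromagnet on $\Z^d$ is asymptotic to $q/2d$ as $d\to\infty$. For $\beta\le(1-\epsilon)q/2d$ the Gibbs measure is unique. For every $\beta\ge(1+\epsilon)q/2d$ the sublattice symmetry is broken, and the color densities on the two sublattices are asymptotically those of mean-field theory. In particular, the six ordered phases of the $3$-state model coexist throughout this range. The best previous bound on the critical inverse temperature was of order $d^{-1/4}\log^{3/2}d$.
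\end{abstract}

\maketitle

\section{Introduction}

In the $q$-state antiferromagnetic (AF) Potts model, each vertex $v$ of a graph receives a color $f(v)\in[q]:=\{1,\dots,q\}$. A coloring $f$ has weight $e^{-\beta H(f)}$, where $\beta\ge0$ is the inverse temperature and $H(f)$ is the number of edges whose endpoints have the same color. At $\beta=\infty$ one obtains a uniformly random proper coloring.

Koteck\'y~\cite{Kot} predicted that, on $\Z^d$ with $d$ large, the $3$-state model has six ordered phases at low temperature. In these \emph{broken-sublattice-symmetry} (BSS) phases, one color is favored on one sublattice and the other two colors are favored on the other. Feldheim and Spinka~\cite{FS} proved this for $\beta\ge C\log d$. They noted that Dobrushin's criterion gives uniqueness for $\beta\le c/d$, and suggested that $1/d$ is the true order of the critical inverse temperature. Peled and Spinka~\cite{PS2} then established long-range order for every $q\ge3$ under the conditions
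\begin{equation}\label{eq:PS}
d\ge Cq^{12}\log^6q\qquad\text{and}\qquad \beta\ge Cq^2d^{-1/4}\log^{3/2}d .
\end{equation}
To our knowledge this is the best bound to date.

Here we close the gap for every fixed $q$. The critical inverse temperature is of order $1/d$, and its leading constant is the one given by mean-field theory.

\subsection{Main result}

Fix $q\ge3$. Let $\Sigma$ be the set of probability vectors on $[q]$, equipped with the Euclidean norm, and let $\Ent$ denote Shannon entropy. The mean-field functional at coupling $b$ is
\[ F_b(m,m'):=\Ent(m)+\Ent(m')-b\ip{m}{m'},\qquad m,m'\in\Sigma .\]
A \emph{pattern} is a set $A\subset[q]$ of size $\lfloor q/2\rfloor$ or $\lceil q/2\rceil$. We write $\cP$ for the set of patterns and $\bar A:=[q]\setminus A$. There are six patterns when $q=3$.

\begin{prop}\label{prop:MF}
For $b>q$ there are strictly positive vectors $p^A=p^A(b)\in\Sigma$, $A\in\cP$, such that the maximizers of $F_b$ are exactly the pairs $(p^A,p^{\bar A})$. The vector $p^A$ is constant on $A$ and on $\bar A$, is strictly larger on $A$, and satisfies $b^2p^A_ap^{\bar A}_a<1$ for all $a\in[q]$. It is continuous in $b$, and tends to the uniform distribution on $A$ as $b\to\infty$.
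\end{prop}

We let $p^A(\infty)$ be this limit, and we always take $b:=2d\beta$. Let $\T:=(\Z/L\Z)^d$, where $L\ge8$ is a multiple of $4$, and let $\mu_{\T,\beta}$ be the AF Potts measure on $\T$. A vertex is even or odd according to the sum of its coordinates. Denote by $\rho_{\rm e}(f),\rho_{\rm o}(f)\in\Sigma$ the empirical distributions of the colors of the even and odd vertices.

\begin{thm}\label{thm:main}
For every $q\ge3$ and $\epsilon>0$ there exist $C_0,d_0$ such that the following holds for all $d\ge d_0$, all $L\ge8$ divisible by $4$ and all
\[ (1+\epsilon)\frac{q}{2d}\le\beta\le\infty .\]
With $\mu_{\T,\beta}$-probability at least $1-\exp(-2^{d/2})$, there is a pattern $A$ for which
\begin{equation}\label{eq:order}
\|\rho_{\rm e}(f)-p^A\|\le\frac{C_0}{\log d}\qquad\text{and}\qquad\|\rho_{\rm o}(f)-p^{\bar A}\|\le\frac{C_0}{\log d}.
\end{equation}
\end{thm}

By Proposition~\ref{prop:MF}, the entries of $p^A$ are bounded away from $1/q$, uniformly in $b\ge(1+\epsilon)q$. Thus, for large $d$, \eqref{eq:order} implies that each color in $A$ occupies more than a $1/q$ fraction of the even sublattice and less than a $1/q$ fraction of the odd one, while the reverse holds for the colors in $\bar A$.

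\subsection{Gibbs states}

Gibbs measures on $\Z^d$ are defined by the Dobrushin--Lanford--Ruelle (DLR) equations; see~\cite{Geo}. A measure is \emph{periodic} if it is invariant under a full-rank lattice of translations. For a coloring of $\Z^d$, let $\rho_{\rm e}(f)$ and $\rho_{\rm o}(f)$ be the limits of the corresponding empirical distributions in $\{-N,\dots,N\}^d$ as $N\to\infty$. Let $\Omega_A$ be the event that both limits exist and satisfy~\eqref{eq:order}. For large $d$ these events are pairwise disjoint.

\begin{thm}\label{thm:gibbs}
Let $q,\epsilon,d,\beta$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}[\quad(a)]
\item For each pattern $A$ there is a Gibbs measure $\mu^A$ which is invariant under the parity-preserving automorphisms of $\Z^d$ and satisfies $\mu^A(\Omega_A)=1$. The law of $f(v)$ under $\mu^A$ is within $C_0/\log d$ of $p^A$ for even $v$, and of $p^{\bar A}$ for odd $v$.
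\item If $\beta<\infty$, then every periodic Gibbs measure gives probability one to $\bigcup_{A\in\cP}\Omega_A$.
\end{enumerate}
\end{thm}

Since each $\Omega_A$ is a tail event, there are at least $|\cP|$ extremal Gibbs measures. The next result shows that the range of $\beta$ is asymptotically optimal.

\begin{thm}\label{thm:unique}
For every $q\ge3$ and $\epsilon>0$ there exists $d_0$ such that the Gibbs measure on $\Z^d$ is unique whenever $d\ge d_0$ and $\beta\le(1-\epsilon)q/2d$.
\end{thm}

As in~\cite{FS}, let $\beta_c(d)$ be the supremum of the $\beta$ with a unique Gibbs measure, and let $\beta'_c(d)$ be the infimum of the $\beta$ with more than one.

\begin{cor}\label{cor:critical}
For every fixed $q\ge3$,
\[ \lim_{d\to\infty}2d\,\beta'_c(d)=\lim_{d\to\infty}2d\,\beta_c(d)=q .\]
\end{cor}

For $q=3$ this confirms the order of magnitude suggested in~\cite[Section~1.3]{FS}.

\subsection{Remarks and open problems}

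\mbox{}

\smallskip\noindent{\bf The structure of a single phase.}
In their ranges of $\beta$, the contour methods of~\cite{FS,PS2} give information which we do not obtain. They treat fixed boundary conditions, bound deviations from the pattern much more sharply, and show that the ordered measures are extremal. We expect that each $\mu^A$ is extremal, and is the only periodic Gibbs measure supported on $\Omega_A$, for all finite $\beta\ge(1+\epsilon)q/2d$. We do not prove this.

\smallskip\noindent{\bf The critical window.}
Corollary~\ref{cor:critical} identifies only the leading term. It remains open whether $\beta_c=\beta'_c$, and whether $2d\,\beta_c=q+O(1/d)$. Our results also do not address low dimensions, or $q$ growing with $d$ at an explicit rate.

\subsection{Discussion}

At zero temperature, long-range order was proved for $q=3$ by Peled~\cite{Pel} and by Galvin, Kahn, Randall and Sorkin~\cite{GKRS}, and for general $q$ by Peled and Spinka~\cite{PS1}. On the disordered side, Dobrushin's criterion gives uniqueness for $\beta\le q/(4d+2)$ (see~\cite{PS2}), which is half of the true threshold. On the $2d$-regular tree the threshold is $1-e^{-\beta}=q/2d$; see Bencs, de Boer, Buys and Regts~\cite{BBBR} for large degrees and Wu, Xu and Yang~\cite{WXY} for all degrees. Corollary~\ref{cor:critical} says that $\Z^d$ and the tree agree to leading order. For even $q$, the tree analogue of Proposition~\ref{prop:MF} is due to Galanis, \v Stefankovi\v c and Vigoda~\cite{GSV}. The odd case, which we have not found in the literature, is more delicate.

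Biskup and Chayes~\cite{BC} compare high-dimensional models with mean-field theory by means of infrared bounds. These rely on reflection positivity through bonds, which the AF Potts interaction lacks for $q\ge3$. Reflection positivity through sites does hold, and gives the chessboard estimate.

The work closest to ours in method is that of Hadas and Peled~\cite{HP}. They prove phase coexistence for the hard-core model at fugacity $C\log d/d$, and conjecture the asymptotically sharp threshold for that model. We follow their strategy of combining free energy estimates, isoperimetry on a block of bounded side length, and the chessboard estimate. Sparse exposure of the spins also appears in their work, and is related to the conditioning technique of~\cite{RT}. Our entropy comparison with a complete bipartite graph refines an argument of Kahn~\cite{Kahn} and Galvin and Tetali~\cite{GT}. Theorem~\ref{thm:gibbs}(b) uses the forbidden gap argument of Biskup and Koteck\'y~\cite{BK}. What allows us to reach the exact constant is a separate estimate for each lattice direction, combined with the influence inequality of Kahn, Kalai and Linial~\cite{KKL}.

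\subsection{Proof outline}

\mbox{}

\smallskip\noindent{\bf The local phase.}
We assign a pattern to each vertex according to the empirical distribution of the colors of its neighbors. A comparison with the complete bipartite graph shows that the patterns at the ends of a random edge are compatible with probability $1-O(1/d)$. This holds under every measure whose free energy is nearly optimal.

\smallskip\noindent{\bf Influences.}
We view a block $\{0,1,2\}^d$ as an image of the hypercube $\{0,1\}^{2d}$. The preceding estimate says that the local phase has bounded total influence on the hypercube. This is not enough, since it allows a flat interface that cuts the block in two. Indeed, when $\beta$ is of order $1/d$, such an interface costs only $O(1/d)$ per site, which is the size of the error in the mean-field approximation. However, a function of bounded total influence is nearly constant unless a single coordinate has large influence.

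\smallskip\noindent{\bf Layers.}
To rule out an influential direction, we cut the torus into layers perpendicular to it. We then restack conditionally independent copies of one layer. Most of the mean-field error comes from within the layers, and it cancels exactly in this comparison. It follows that each direction has influence $O(d^{-1/4})$. The chessboard estimate then makes disordered blocks doubly exponentially unlikely in $d$, and a Peierls argument completes the proof.

\subsection{Organization of the article}

Section~\ref{sec:prelim} collects standard tools. In Section~\ref{sec:main} we state three key lemmas and deduce Theorem~\ref{thm:main} from them. Two of the lemmas are proved in Section~\ref{sec:entropy}. The third is proved in Section~\ref{sec:MF}, together with Proposition~\ref{prop:MF}. Section~\ref{sec:gibbs} contains the proofs of Theorems~\ref{thm:gibbs} and~\ref{thm:unique}.

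\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\Delta:=2d$ and $n:=L^d$, and $N(v)$ for the set of neighbors of $v$. Given a coloring $f$, let $X_v\in\Sigma$ be the point mass at $f(v)$, and let
\[ m_v:=\frac1\Delta\sum_{u\in N(v)}X_u .\]
A \emph{weight} at $v$ is a probability vector $w$ on $N(v)$ whose entries are at most $4/\Delta$. We set $m^w_v:=\sum_uw_uX_u$. For $b<\infty$ and $m\in\Sigma$, define
\[ W(m):=\sum_{a\in[q]}e^{-bm_a},\qquad T(m):=\big(e^{-bm_a}/W(m)\big)_{a\in[q]} .\]
Under the Potts measure, the colors on an independent set of vertices are conditionally independent given all other colors, and $f(v)$ has conditional law $T(m_v)$. We abbreviate $F:=F_b$ and $F^*:=\max F$. Writing $D$ for relative entropy, we have
\begin{equation}\label{eq:FT}
F(m,m')=\Ent(m)+\log W(m)-D(m'\,\|\,T(m)).
\end{equation}
In particular, $p^{\bar A}=T(p^A)$. The number $\chi:=\ip{p^A}{p^{\bar A}}$ does not depend on $A$, by symmetry.

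\smallskip\noindent{\bf Policy on constants.} The symbols $C$ and $c$ denote positive constants which depend only on $q$ and $\epsilon$ and may change between occurrences. They never depend on $d$, $L$ or $\beta$. We assume throughout that $d$ is large in terms of $q$ and $\epsilon$.

\subsection{Entropy}

For $\beta<\infty$, let $Z$ be the partition function of $\mu:=\mu_{\T,\beta}$. Every law $\nu$ on colorings of $\T$ satisfies
\begin{equation}\label{eq:var}
\cF(\nu):=\Ent(\nu)-\beta\,\E_\nu H=\log Z-D(\nu\|\mu).
\end{equation}
The product measure with marginals $p^A$ and $p^{\bar A}$ on the two sublattices shows that $\log Z\ge nF^*/2$.

We use the chain rule, the convexity of $D$, Pinsker's inequality, and the bound
\begin{equation}\label{eq:DV}
\E_\nu g\le D(\nu\|\pi)+\log\E_\pi e^{g}.
\end{equation}
If $\pi$ is a product measure and $\mathcal S$ is a family of sets of coordinates that covers each coordinate at most $k$ times, then the marginals satisfy
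\begin{equation}\label{eq:shearer}
\sum_{S\in\mathcal S}D(\nu_S\|\pi_S)\le k\,D(\nu\|\pi).
\end{equation}
Finally, suppose that $w$ is a weight at $v$ and that the colors on $N(v)$ are independent. Hoeffding's inequality then gives
\begin{equation}\label{eq:hoeffding}
\E\exp\big(c\Delta\|m^w_v-\E m^w_v\|^2\big)\le C .
\end{equation}

\subsection{Influences}

For $\omega\in\{0,1\}^N$, let $\omega^k$ be obtained by flipping the $k$-th coordinate. For a function $g$ on $\{0,1\}^N$ and a uniform $\omega$, let $I_k(g):=\Pr(g(\omega)\ne g(\omega^k))$. We use Talagrand's form of the Kahn--Kalai--Linial inequality.

\begin{lemma}[\cite{KKL,Tal}]\label{lem:KKL}
There is an absolute constant $C$ such that every $g\colon\{0,1\}^N\to\{0,1\}$ satisfies $\Var g\le C\sum_kI_k(g)/\log(e/I_k(g))$.
\end{lemma}

\subsection{The chessboard estimate}

A \emph{block} is a set $B_z:=2z+\{0,1,2\}^d$, where $z\in\Z^d$. The torus has $n/2^d$ blocks, indexed by $z\in(\Z/\frac L2\Z)^d$. A \emph{block event} $E$ is an event which depends only on $f|_{B_0}$ and is invariant under the reflections $x_i\mapsto2-x_i$. We write $E(z)$ for its translate to $B_z$. By the Markov property, $\mu$ is reflection positive with respect to reflections in coordinate hyperplanes of vertices. This gives the following.

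\begin{lemma}[\cite{FILS}; see also~\cite{Bis}]\label{lem:chess}
For block events $E_1,\dots,E_k$ and distinct $z_1,\dots,z_k$,
\[ \mu\Big(\bigcap_{j}E_j(z_j)\Big)\le\prod_j\mu\Big(\bigcap_zE_j(z)\Big)^{2^d/n}.\]
\end{lemma}

\section{The local phase and the proof of the main theorem}\label{sec:main}

Until Section~\ref{sec:unique} we assume that $\beta\ge(1+\epsilon)q/2d$. The three key lemmas are stated for $\beta<\infty$. The first is a quantitative version of Proposition~\ref{prop:MF}, in which square roots of vectors are taken entrywise.

\begin{lemma}\label{lem:stability}
The following hold uniformly in $(1+\epsilon)q\le b<\infty$.
\begin{enumerate}[\quad(a)]
\item $\|p^A-p^{A'}\|\ge c$ for distinct patterns $A,A'$.
\item $\ip{p^A}{p^{A'}}+\ip{p^{\bar A}}{p^{\bar A'}}\ge2\chi+c$ for patterns $A,A'$ with $A'\ne\bar A$.
\item For all $m,m'\in\Sigma$,
\[ F^*-F(m,m')\ge c\min_{A\in\cP}\Big(\big\|\sqrt m-\sqrt{p^A}\big\|^2+\big\|\sqrt{m'}-\sqrt{p^{\bar A}}\big\|^2\Big).\]
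\end{enumerate}
\end{lemma}

For $m\in\Sigma$, let $\kappa(m)$ be the pattern $A$ for which $p^{\bar A}$ is closest to $m$, with ties broken by a fixed order on $\cP$. The \emph{local phase} at $v$ is $\kappa_v:=\kappa(m_v)$. It should be thought of as the set of colors that $v$ prefers. In an ordered region, adjacent vertices have complementary local phases.

Call a law $\nu$ on colorings of $\T$ \emph{near-optimal} if $D(\nu\|\mu)\le n/d^2$. No symmetry of $\nu$ is assumed. In the next two lemmas, $f$ has a near-optimal law, and $v$ is a uniformly random vertex independent of $f$.

\begin{lemma}\label{lem:total}
Let $u$ be a uniformly random neighbor of $v$, and let $w$ be a random weight at $v$, where $(v,u,w)$ is independent of $f$. Then
\begin{enumerate}[\quad(a)]
\item $\E\|m_v-p^{\bar\kappa_v}\|^2+\E\|T(m_v)-p^{\kappa_v}\|^2\le C/d$;
\item $\E\|m_v^w-m_v\|^2\le C/d$ and $\Pr(\kappa(m_v^w)\ne\kappa_v)\le C/d$;
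\item $\Pr(\kappa_u\ne\bar\kappa_v)\le C/d$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:direction}
For every $1\le i\le d$, we have $\Pr(\kappa_{v+e_i}\ne\bar\kappa_v)\le Cd^{-1/4}$.
\end{lemma}

\subsection{Ordered blocks}

We parametrize $B_z$ by the map
\[ \iota(\omega):=2z+(\omega_1+\omega_{d+1},\dots,\omega_d+\omega_{2d}),\qquad\omega\in\{0,1\}^{2d},\]
which preserves adjacency and parity. Take $\omega$ uniform. If the block is also uniform, then $\iota(\omega)$ is a uniform vertex of $\T$. Moreover, $\{\iota(\omega),\iota(\omega^k)\}$ is a uniform edge in direction $k$, with directions read modulo $d$.

The \emph{even} and \emph{odd averages} of the block are the expectations of $X_{\iota(\omega)}$ conditioned on the parity of $\omega$. The averages of a face of the block are defined in the same way, conditioning also on $\omega_i=\omega_{d+i}=0$ or on $\omega_i=\omega_{d+i}=1$. They depend only on the coloring of that face, and are the same for the two blocks that share it.

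Say that a block is \emph{$A$-ordered} if, for the block and for each of its $2d$ faces, the even average is within $C_1/\log d$ of $p^A$ and the odd average is within $C_1/\log d$ of $p^{\bar A}$. The constant $C_1$ is chosen in the next proof. By Lemma~\ref{lem:stability}(a), which extends to $b=\infty$ by continuity, a block is $A$-ordered for at most one $A$, and two ordered blocks that share a face have the same pattern. Write $\Theta(z):=A$ if $B_z$ is $A$-ordered, and $\Theta(z):=*$ if it is not ordered. Set
\[ \theta:=(2d+2)\exp(-2^d/d^2).\]

\begin{lemma}\label{lem:blocks}
For $(1+\epsilon)q/2d\le\beta\le\infty$ and every set $S$ of block indices, $\mu(\Theta|_S\equiv*)\le\theta^{|S|}$.
\end{lemma}

\begin{proof}
Suppose first that $\beta<\infty$. Given a block, define
\[ m_\omega:=\frac1{2d}\sum_{k=1}^{2d}X_{\iota(\omega^k)},\qquad
\Psi(\omega):=\begin{cases}\kappa(m_\omega)&\text{if $\omega$ is even,}\\ \overline{\kappa(m_\omega)}&\text{if $\omega$ is odd,}\end{cases}\]
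and let $Y$ be the average over $\omega$ of $\|m_\omega-p^{\overline{\kappa(m_\omega)}}\|$. Note that $m_\omega=m^w_{\iota(\omega)}$ for a weight $w$ that does not depend on $f$. The numbers $Y$ and $I_k(\Psi)$ are determined by the coloring of the block. They are invariant under its reflections, since a reflection amounts to flipping both $\omega_i$ and $\omega_{d+i}$.

For a near-optimal law and a uniformly random block, Lemmas~\ref{lem:total} and~\ref{lem:direction} give
\begin{equation}\label{eq:blockmeans}
\E Y\le Cd^{-1/2},\qquad \E\sum_kI_k(\Psi)\le C_2,\qquad \E I_k(\Psi)\le Cd^{-1/4}\quad(1\le k\le 2d),
\end{equation}
for a constant $C_2$. Consider the $2d+2$ block events
\begin{equation}\label{eq:bad}
\{Y>d^{-1/3}\},\qquad\Big\{\sum_kI_k(\Psi)>C_2\Big\},\qquad\{I_k(\Psi)>d^{-1/5}\}\quad(1\le k\le2d).
\end{equation}
Each such event $E$ satisfies $\mu(\bigcap_zE(z))\le e^{-n/d^2}$. Otherwise, $\mu$ conditioned on $\bigcap_zE(z)$ would be near-optimal and would violate~\eqref{eq:blockmeans}. By Lemma~\ref{lem:chess} and a union bound, the probability that each block of $S$ satisfies one of the events~\eqref{eq:bad} is at most $\theta^{|S|}$.

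It remains to show that a block satisfying none of them is ordered. Apply Lemma~\ref{lem:KKL} to the indicator of $\{\Psi=A\}$ and sum over $A\in\cP$. This gives
\[ 1-\sum_A\Pr(\Psi(\omega)=A)^2\le C/\log d .\]
Hence there is a pattern $A$ with $\Pr(\Psi(\omega)\ne A)\le C/\log d$. As $Y\le d^{-1/3}$, the average of $\|m_\omega-p^A\|$ over odd $\omega$ is at most $C/\log d$, and so is the average of $\|m_\omega-p^{\bar A}\|$ over even $\omega$. The same holds within any face, because a face carries a quarter of the $\omega$ of each parity. The average of $m_\omega$ over the $\omega$ of one parity equals the block's average of the opposite parity. For a face this holds up to $C/d$, since all but two of the $2d$ flips stay in the face. Thus the block is $A$-ordered if $C_1$ is large enough.

For $\beta=\infty$, let $\beta\to\infty$ with $\T$ fixed. The measures converge, and so do the vectors $p^A$. A block that is not ordered for $\beta=\infty$ is not ordered for any sufficiently large $\beta$. The bound therefore passes to the limit.
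\end{proof}

\subsection{The Peierls argument}

Let $U(z,z')$ be the complement of the event $\{\Theta(z)=\Theta(z')\ne*\}$. When $z'=z+\ell e_i$ with $1\le\ell\le L/4$, the \emph{square} of the pair $(z,z')$ is the set of block indices $z+\{0,\dots,\ell\}e_i+\{0,\dots,\ell\}e_{i+1}$, where $e_{d+1}:=e_1$.

\begin{lemma}\label{lem:peierls}
If $(z_j,z_j')$, $1\le j\le M$, are such pairs and their squares are disjoint, then $\mu\big(\bigcap_jU(z_j,z'_j)\big)\le(3\theta)^M$. Consequently, $\mu(U(z,z'))\le3d\theta$ for all $z,z'$.
\end{lemma}

\begin{proof}
On $U(z_j,z_j')$, no nearest-neighbor path of ordered blocks joins $z_j$ to $z_j'$ within the square. By planar duality, the square then contains a self-avoiding path of unordered blocks, with diagonal steps allowed, from the side $[z_j,z_j']$ to one of the other three sides. If this path has $k$ blocks, it starts within distance $k-1$ of $z_j$ or $z_j'$. So there are at most $2k\cdot8^{k-1}$ such paths. Since $\sum_{k\ge1}2k\,8^{k-1}\theta^k\le3\theta$, the first claim follows from Lemma~\ref{lem:blocks} by a union bound over the $M$ disjoint paths. For the second claim, pass from $z$ to $z'$ by changing one coordinate at a time.
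\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\phi_A$ be the fraction of blocks that are $A$-ordered. Averaging the second claim of Lemma~\ref{lem:peierls} over $z$ and $z'$ gives $\E[1-\sum_A\phi_A^2]\le3d\theta$. Since $\max_A\phi_A\ge\sum_A\phi_A^2$, some pattern has $\phi_A\ge1-1/d$, except with probability at most $3d^2\theta\le\exp(-2^{d/2})$. Now $\rho_{\rm e}$ and $\rho_{\rm o}$ are the means over all blocks of the even and odd block averages. Hence $\phi_A\ge1-1/d$ implies~\eqref{eq:order} with $C_0:=C_1+1$.
\end{proof}

\section{Entropy and layers}\label{sec:entropy}

This section proves Lemmas~\ref{lem:total} and~\ref{lem:direction}, assuming Lemma~\ref{lem:stability}. Here $\beta<\infty$, and $f$ has a near-optimal law $\nu$.

\subsection{The complete bipartite graph}

For $\xi\in[q]^\Delta$, let $m=m(\xi)$ be its empirical distribution, and define $m^w$ as before. The Potts model on $K_{\Delta,\Delta}$ has partition function $Z_K$ and one-side marginal $\pi$ given by
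\[ Z_K=\sum_\xi W(m)^\Delta,\qquad\pi(\xi)=W(m)^\Delta/Z_K .\]
For a proper subset $J$ of the coordinates, let $\pi(\cdot|\xi_J)\in\Sigma$ be the conditional law, given $\xi_J$, of any coordinate outside $J$. Set $G(m):=F^*-F(m,T(m))$.

\begin{lemma}\label{lem:K}
We have $Z_K\le Ce^{\Delta F^*}$. Moreover, $\E_\pi e^{c\Delta g}\le C$ whenever $g$ is one of the functions
\[ G(m),\qquad\|m^w-m\|^2,\qquad\|\pi(\cdot|\xi_J)-m\|^2,\]
where $w$ is a weight and $\Delta/4\le|J|<\Delta$.
\end{lemma}

\begin{proof}
By~\eqref{eq:FT}, $W(m)^\Delta=\exp\big(\Delta(F^*-\Ent(m)-G(m))\big)$. A product measure shows that $Z_K\ge e^{\Delta F^*}$. So the claims about $Z_K$ and $G$ both follow from
\begin{equation}\label{eq:laplace}
\sum_\xi e^{-\Delta\Ent(m)-\Delta G(m)/2}\le C .
\end{equation}
Group the $\xi$ by their color counts $n_a=\Delta m_a$. By Stirling's formula, the size of a group times $e^{-\Delta\Ent(m)}$ is at most $C\sqrt\Delta\prod_a(1+n_a)^{-1/2}$. Some color $a_0$ has $n_{a_0}\ge\Delta/q$, and its count is determined by the other counts. By Lemma~\ref{lem:stability}(c), the sum in~\eqref{eq:laplace} is therefore at most
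\[ C\sum_{A\in\cP}\sum_{a_0}\prod_{a\ne a_0}\ \sum_{k\ge0}\frac{\exp\big(-c(\sqrt k-\sqrt{\Delta p^A_a})^2\big)}{\sqrt{1+k}} .\]
Splitting the innermost sum into the ranges $j^2\le k<(j+1)^2$ shows that it is bounded by $C$. This proves~\eqref{eq:laplace}.

Given the colors on the other side of $K_{\Delta,\Delta}$, the coordinates of $\xi$ are independent with a common law $r$. By~\eqref{eq:hoeffding}, the stated exponential bound holds for $\|m^w-r\|^2$, for every weight $w$. By the triangle and Cauchy--Schwarz inequalities, it then holds for $\|m^w-m\|^2$. Finally, let $w$ be uniform on $J$. As $\pi(\cdot|\xi_J)-m^w=\E[r-m^w\,|\,\xi_J]$, Jensen's inequality gives the bound for $\|\pi(\cdot|\xi_J)-m^w\|^2$, and hence for the last function.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:total}}

Give the even vertices independent uniform labels $t_u\in[0,1]$, independently of $f$. For even $u$, let $P_u$ be the conditional law of $f(u)$ given the labels and the colors of all even vertices with smaller labels. For an odd neighbor $v$ of $u$, let $J_{v,u}$ be the set of vertices of $N(v)$ whose labels are smaller than $t_u$, and put $\pi_{v,u}:=\pi(\cdot\,|\,f|_{J_{v,u}})$. The chain rule gives
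\[ \Ent(f|_\Even)=-\sum_{u\in\Even}\E\log P_u(f(u)),\qquad \log\pi(f|_{N(v)})=\sum_{u\in N(v)}\log\pi_{v,u}(f(u)).\]
Given the even colors, an odd vertex $v$ contributes at most $\log W(m_v)$ to entropy minus energy. Since $\Delta\log W(m_v)=\log Z_K+\log\pi(f|_{N(v)})$, we obtain
\begin{align*}
\cF(\nu)&\le\Ent(f|_\Even)+\sum_{v\in\Odd}\E\log W(m_v)\\
&=\frac n{2\Delta}\log Z_K-\frac1\Delta\sum_{v\in\Odd}\sum_{u\in N(v)}\E D(P_u\|\pi_{v,u}).
\end{align*}
On the other hand, $\cF(\nu)\ge nF^*/2-n/d^2$ by~\eqref{eq:var}. Lemma~\ref{lem:K} thus yields
\begin{equation}\label{eq:deficit}
\sum_{v\in\Odd}\sum_{u\in N(v)}\E D(P_u\|\pi_{v,u})\le Cn .
\end{equation}

\smallskip\noindent{\bf Parts (a) and (b).}
Let $D_v$ be the relative entropy of the law of $f|_{N(v)}$ with respect to $\pi$. By the chain rule and convexity, $D_v$ is at most the inner sum in~\eqref{eq:deficit}. So $D_v$ has average at most $C$ over the odd vertices. The same argument with the parities exchanged covers the even vertices. By~\eqref{eq:DV}, each function $g$ in Lemma~\ref{lem:K} satisfies, for every fixed $v$,
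\begin{equation}\label{eq:transfer}
\E g(f|_{N(v)})\le C(1+D_v)/d .
\end{equation}
Lemma~\ref{lem:stability}(c) provides a pattern $A$ with
\[ \|m-p^{\bar A}\|^2+\|T(m)-p^A\|^2\le CG(m).\]
We may take $A=\kappa(m)$. Indeed, this choice is forced by Lemma~\ref{lem:stability}(a) when $G(m)\le c$, and otherwise the inequality is trivial. Now~\eqref{eq:transfer} gives part~(a) and the first bound in~(b). The event $\kappa(m_v^w)\ne\kappa_v$ implies $\|m^w_v-p^{\bar\kappa_v}\|\ge c$, so Markov's inequality gives the second bound.

\smallskip\noindent{\bf Part (c).}
Let $u$ be a uniform even vertex, and let $v,v'$ be independent uniform neighbors of $u$. By~\eqref{eq:deficit} and Pinsker's inequality, $\E\|P_u-\pi_{v,u}\|^2\le C/d$. Given $t_u>1/2$, we have $|J_{v,u}|\ge\Delta/4$ with probability at least $1-e^{-cd}$. Applying~\eqref{eq:transfer} conditionally on the labels, we get
\[ \E\big[\|P_u-m_v\|^2\,;\,t_u>1/2\big]\le C/d .\]
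The same holds for $v'$. As $m_v$ and $m_{v'}$ are independent of the labels, it follows that $\E\|m_v-m_{v'}\|^2\le C/d$. By part~(a) and Lemma~\ref{lem:stability}(a),
\begin{equation}\label{eq:twostep}
\Pr(\kappa_v\ne\kappa_{v'})\le C/d .
\end{equation}

Now condition on the even colors, and compare the conditional law of the odd colors under $\nu$ with the product measure $\bigotimes_xT(m_x)$. The expected relative entropy is at most $D(\nu\|\mu)\le n/d^2$. By~\eqref{eq:shearer}, the expected relative entropy of the marginals on $N(u)$ is at most $C/d$, on average over $u$. Hence~\eqref{eq:DV} and~\eqref{eq:hoeffding} give
\[ \E\Big\|m_u-\frac1\Delta\sum_{x\in N(u)}T(m_x)\Big\|^2\le C/d .\]
By part~(a) and~\eqref{eq:twostep}, $\E\|T(m_{v'})-p^{\kappa_v}\|^2\le C/d$. Averaging over $v'$ and combining the last two bounds, we find that $\E\|m_u-p^{\kappa_v}\|^2\le C/d$. Thus $\bar\kappa_u=\kappa_v$ with probability at least $1-C/d$. Since $\{u,v\}$ is a uniform edge, this is part~(c). \qed

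\subsection{Proof of Lemma~\ref{lem:direction}}

We take $i=1$, and call the sets $\T_j:=\{x\in\T:x_1=j\}$ \emph{layers}. Let $m_v^\circ$ be the empirical distribution of the colors of the $2d-2$ neighbors of $v$ in its own layer, and let $\kappa_v^\circ:=\kappa(m_v^\circ)$. Then $\|m^\circ_v-m_v\|\le C/d$, and $\kappa_v^\circ=\kappa_v$ with probability at least $1-C/d$, by Lemma~\ref{lem:total}(b). Put
\[ \delta:=\Pr(\kappa_{v+e_1}\ne\bar\kappa_v),\qquad\eta:=\Pr(f(v)=f(v+e_1)).\]
The lemma follows from the two inequalities
\begin{equation}\label{eq:two}
\chi+c\,\delta-Cd^{-1/2}\le\eta\le\chi+Cd^{-1/4}.
\end{equation}

\smallskip\noindent{\bf The lower bound.}
Partition $\T$ into four independent sets according to the parity of the vertex and the parity of its first coordinate. Let $V_x$ be the part containing $x$. For each part $V$, the chain rule and~\eqref{eq:shearer} give
\[ \sum_{x\in V}\E D\big(\E[X_x\mid f|_{V^c}]\,\big\|\,T(m_x)\big)\le n/d^2 .\]
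Suppose that, for each $x$, the vector $Y_x\in\Sigma$ is determined by the colors outside $V_x$. Pinsker's inequality and Lemma~\ref{lem:total}(a) then show that
\begin{equation}\label{eq:DLR}
\big|\E\ip{Y_v}{X_v-p^{\kappa_v^\circ}}\big|\le Cd^{-1/2}.
\end{equation}
The two layers adjacent to $x$ are disjoint from $V_x$. We may therefore apply~\eqref{eq:DLR} with $Y_x=X_{x-e_1}$, and then with $Y_x=p^{\kappa^\circ_{x+e_1}}$. This gives
\[ \eta=\E\ip{X_v}{X_{v+e_1}}\ge\E\ip{p^{\kappa_v}}{p^{\kappa_{v+e_1}}}-Cd^{-1/2}.\]
Let $e$ be a uniform unit vector. The pair $(v+e,v+e+e_1)$ has the same law as $(v,v+e_1)$. By Lemma~\ref{lem:total}(c), its local phases are $(\bar\kappa_v,\bar\kappa_{v+e_1})$ with probability at least $1-C/d$. Hence
\[ 2\eta\ge\E\big[\ip{p^{\kappa_v}}{p^{\kappa_{v+e_1}}}+\ip{p^{\bar\kappa_v}}{p^{\bar\kappa_{v+e_1}}}\big]-Cd^{-1/2},\]
and Lemma~\ref{lem:stability}(b) gives the lower bound in~\eqref{eq:two}.

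\smallskip\noindent{\bf The upper bound.}
Let $H_j$ be the number of monochromatic edges inside $\T_j$, and let $\cF_j:=\Ent(f|_{\T_j})-\beta\E H_j$. Subadditivity of entropy gives
\begin{equation}\label{eq:cut}
\cF(\nu)\le\sum_j\cF_j-\beta n\eta .
\end{equation}
Let $S\subset\T$ contain each vertex independently with probability $\lambda:=d^{-3/2}$, independently of $f$, and put $S_j:=S\cap\T_j$. For $x\in\T_j$, define $Q_x:=\E[X_x\mid S,f|_{S_j}]$.

Fix $j$, $S$ and a unit vector $e\perp e_1$, and construct a new random coloring of $\T$ as follows. Sample $f|_{S_j}$. Given it, sample $L$ independent copies of $f|_{\T_j}$ from its conditional law. Place one copy in each layer, translating every second copy by $e$. The entropy of the new coloring is at least $L(\Ent(f|_{\T_j})-|S_j|\log q)$. Its expected number of monochromatic edges is
\[ L\,\E H_j+L\sum_{x\in\T_j}\E\big[\ip{Q_x}{Q_{x+e}}\,\big|\,S\big].\]
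By~\eqref{eq:var}, its free energy is at most $\log Z$. Averaging over $S$ and over uniform $j$ and $e\perp e_1$ gives
\[ \log Z\ge\sum_j\cF_j-\lambda n\log q-\beta n\,\E\ip{Q_v}{Q_{v+e}} .\]
We compare this with~\eqref{eq:cut}, using $\cF(\nu)\ge\log Z-n/d^2$ and $\beta\ge1/d$. The terms $\cF_j$ cancel, and we obtain
\begin{equation}\label{eq:restack}
\eta\le\E\ip{Q_v}{Q_{v+e}}+Cd^{-1/2}=\E\ip{X_v}{\hat m_v}+Cd^{-1/2},
\end{equation}
where $\hat m_x:=\E[m_x^\circ\mid S,f|_{S_j}]$ for $x\in\T_j$.

It remains to show that $\hat m_v$ is close to $m_v^\circ$. Let $k(x,y)$ be the three-step transition probability of simple random walk within a layer, and note that $k(x,y)\le C/d^2$. For $x\in\T_j$, consider the estimator
\[ \tilde m_x:=\lambda^{-1}\sum_{y\in S_j}k(x,y)X_y .\]
Given $f$, its variance is at most $\lambda^{-1}\sum_yk(x,y)^2\le Cd^{-1/2}$. Its conditional mean is the average of $m^\circ_{x+e+e'}$ over unit vectors $e,e'\perp e_1$. Lemma~\ref{lem:total}(a) and~(c) show that $\E\|m^\circ_{v+e+e'}-m^\circ_v\|^2\le C/d$. Since conditional expectation minimizes the mean square error,
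\[ \E\|\hat m_v-m_v^\circ\|^2\le\E\|\tilde m_v-m^\circ_v\|^2\le Cd^{-1/2}.\]
Finally,~\eqref{eq:DLR} with $Y_x=m_x^\circ$, together with Lemma~\ref{lem:total}(a), gives $\E\ip{X_v}{m_v^\circ}\le\chi+Cd^{-1/2}$. Substituting these two bounds into~\eqref{eq:restack} gives the upper bound in~\eqref{eq:two}. \qed

\section{The mean-field problem}\label{sec:MF}

This section proves Proposition~\ref{prop:MF} and Lemma~\ref{lem:stability}. It does not use the previous two sections.

\subsection{Reduction to a double well}

Fix $\gamma\ge1$ and define, for $x,y\ge0$,
\[ h(x,y):=(\gamma+1)(x+y)-x\log x-y\log y-xy .\]
We consider the following problem:
\begin{equation}\label{eq:problem}
\text{maximize}\quad\sum_{a\in[q]}h(x_a,y_a)\quad\text{subject to}\quad\sum_ax_a=\sum_ay_a .
\end{equation}
The maximum is attained, since $h\to-\infty$ at infinity. On the set where both sums equal $b$, the objective differs from $bF_b(\cdot/b,\cdot/b)$ by a constant.

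Let $V(s)$ be the maximum of $h$ on the line $x-y=s$. It is attained at the unique point of that line on the curve $\log(xy)+x+y=2\gamma$. Along this curve $x$ increases and $y$ decreases with $s$, and
\[ V'(s)=-\tau,\qquad\text{where}\quad\tau:=\log x+y-\gamma=\tfrac12\log(x/y)-\tfrac12s .\]
Thus~\eqref{eq:problem} amounts to maximizing $\sum_aV(s_a)$ subject to $\sum_as_a=0$.

On the curve, put $z:=\sqrt{xy}$, $r:=\sqrt x-\sqrt y$ and $R:=\sqrt x+\sqrt y$. Then
\[ z+\log z+\frac{r^2}2=\gamma,\qquad R^2=r^2+4z,\qquad s=rR,\qquad\tau=\log\frac{R+r}{R-r}-\frac s2 .\]
Parametrize the curve by $t\in\R$ so that $r(0)=0$ and $r'=R$. The functions $r,s,\tau$ are odd in $t$, and $z,R$ are even. Differentiating the four identities in turn gives
\begin{equation}\label{eq:ode}
z'=-\frac{zs}{1+z},\qquad R'=r\,\frac{1-z}{1+z},\qquad s'=4z+\frac{2r^2}{1+z},\qquad\tau'=2(1-z).
\end{equation}

If $\gamma=1$, then $z<1$ for $t\ne0$. So $V$ is strictly concave, and the only solution of~\eqref{eq:problem} is $x_a=y_a=1$ for all $a$.

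Suppose that $\gamma>1$. On $t\ge0$, the function $z$ decreases from $z(0)>1$ to $0$. Define $t_c>0$ by $z(t_c)=1$. Then $\tau$ decreases on $[0,t_c]$ from $0$ to a value $-\alpha_c<0$. After $t_c$ it increases to infinity, and it vanishes at some $t_*>t_c$. Write $s_c:=s(t_c)$ and $s_*:=s(t_*)$. The even function $V$ is strictly increasing on $[0,s_*]$ and strictly decreasing on $[s_*,\infty)$.

For $0\le\alpha\le\alpha_c$, the solutions of $\tau(t)=\alpha$ are $t_1$, $-t_0$ and $-t_2$, where
\[ 0\le t_0\le t_c\le t_2\le t_*\le t_1 .\]
For $\alpha>\alpha_c$ there is just one solution, and it is positive. We use the subscripts $0,1,2$ for the values of $r,R,s$ at $t_0,t_1,t_2$. The case of odd $q$ rests on the following inequality.

\begin{lemma}\label{lem:roots}
For $\gamma>1$ and $0<\alpha\le\alpha_c$, we have $s_1>s_0+s_2$.
\end{lemma}

\begin{proof}
We first prove the corresponding inequality for $t$, and then transfer it to $s$. By~\eqref{eq:ode}, $R$ decreases on $[0,t_c]$ and increases afterwards. In particular, $R^2\ge R(t_c)^2>4$.

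\smallskip\noindent{\bf Step 1: $\tau(t)/t$ is a strictly concave function of $t^2$.}
Write $w:=r^2$. From~\eqref{eq:ode},
\[ -z''=\frac z{1+z}\,K,\qquad\text{where}\quad K:=s'-\frac{s^2}{(1+z)^2}=4z+\frac{w(2-2z-w)}{(1+z)^2}.\]
Using $dz/dw=-z/(2+2z)$ and $3z\le(1+z)^2$, we find that
\begin{align*}
(1+z)^4\frac{dK}{dw}&=(1+z)^2(2-4z-2z^2-2w)+wz(3-z-w)\\
&\le(1+z)^2(2-4z-w)=(1+z)^2(2-R^2)<0 .
\end{align*}
So $K$ is strictly decreasing in $t\ge0$, and so is $z/(1+z)$. The function $-z'$ vanishes at $0$ and is positive for $t>0$. We have just shown that it is strictly concave as long as $K>0$, and it is decreasing afterwards. Hence $-z'(t)/t$ is strictly decreasing, which means that $z$ is a strictly convex function of $t^2$. The claim follows from the identity $\tau(t)/t=2\int_0^1(1-z(ut))\,du$.

\smallskip\noindent{\bf Step 2: $t_1>t_0+t_2$.}
Let $\sigma:=t_0+t_2$ and consider the cubic polynomial
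\[ P(t):=\alpha\Big(\frac{(t-t_0)(t-t_2)(t+\sigma)}{t_0t_2\sigma}-1\Big).\]
It is odd and equals $-\alpha$ at $t_0$, $t_2$ and $-\sigma$. Hence $P(\sigma)=\alpha$. By Step~1, $(\tau(t)-P(t))/t$ is strictly concave in $t^2$. It vanishes at $t_0^2$ and $t_2^2$, with a double zero if $t_0=t_2=t_c$. It is therefore negative at $\sigma^2$. Thus $\tau(\sigma)<\alpha$, that is, $\sigma<t_1$.

\smallskip\noindent{\bf Step 3: conclusion.}
By~\eqref{eq:ode}, $R'=g\tau'$, where $g:=r/(2+2z)$ is increasing on $t\ge0$. Since $\tau(t_0)=\tau(t_2)$,
\[ R_2-R_0=\int_{t_0}^{t_2}\big(g(t)-g(t_c)\big)\tau'(t)\,dt\ge0 .\]
The same argument for $\alpha=0$ gives $R(t_*)\ge R(0)$, so that $R_1\ge R(0)$. The monotonicity of $R$ on either side of $t_c$ gives $R_1\ge R_2$, as well as $r_1-r_2\ge R_2(t_1-t_2)$ and $r_0\le R(0)t_0$. Altogether,
\[ s_1-s_2\ge R_1(r_1-r_2)\ge R_1R_2(t_1-t_2)>R(0)R_0\,t_0\ge R_0r_0=s_0 .\qedhere\]
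\end{proof}

\subsection{Proof of Proposition~\ref{prop:MF}}

We claim that, for $\gamma>1$, the maximizer of $\sum_aV(s_a)$ subject to $\sum_as_a=0$ is unique up to permutations and a global change of sign. We claim further that it takes one positive and one negative value, that each is taken on a pattern, and that both exceed $s_c$ in absolute value. For even $q$ this is clear, as half of the entries must equal $s_*$ and the rest must equal $-s_*$.

Let $q=2k+1$ and consider a maximizer. It is not the zero vector, so it has entries of both signs. All its entries have the same value $\alpha$ of $\tau=-V'$, by the Lagrange condition. After a change of sign we may assume that $\alpha\ge0$, and then $\alpha\le\alpha_c$. Thus the positive entries equal $s_1$, and the others equal $-s_0$ or $-s_2$. Let $j$ be the number of positive entries.

We first show that $j=k$. If $j>k$, the entries have positive sum, since $s_1\ge s_2\ge s_0$. If $j<k$, change the sign of one negative entry. This preserves the objective and makes the sum positive. Then move the positive entries linearly to $s_*$ and all other entries linearly to $-s_*$. The objective strictly increases along the way. The final sum is $(2j+2-q)s_*<0$, so the sum vanishes at some intermediate time. This contradicts maximality.

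Next we show that $\alpha>0$. Otherwise the maximizer has the three entries $s_*,0,-s_*$ among its coordinates. Regard $s_0,s_1,s_2$ as functions of a small parameter $\alpha'\ge0$, and replace these three entries by $s_1,-u,-s_2$, where $u:=s_1-s_2$. The sum is unchanged. Since $V'(s_1)=-\alpha'$ and $V'(s_2)=\alpha'$,
\[ \frac{d}{d\alpha'}\big(V(s_1)+V(u)+V(s_2)\big)=\big(V'(u)-\alpha'\big)\frac{du}{d\alpha'} .\]
For small $\alpha'>0$ we have $du/d\alpha'>0$, and $s_0<u<s_c$ by Lemma~\ref{lem:roots}. As $V'$ is strictly increasing on $[0,s_c]$ and $V'(s_0)=\alpha'$, the derivative is positive. This again contradicts maximality.

Finally, no entry equals $-s_0$. If one did, the sum would be at least $k(s_1-s_2)-s_0$, which is positive by Lemma~\ref{lem:roots}. In particular $s_2\ne s_0$, so $s_2>s_c$. We conclude that $k$ entries equal $s_1$ and $k+1$ entries equal $-s_2$. The equation $ks_1=(k+1)s_2$ determines $\alpha$, because $s_1$ increases and $s_2$ decreases with $\alpha$. This proves the claim.

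Let $b(\gamma)$ be the common value of the two sums at a solution of~\eqref{eq:problem}. It is well defined for $\gamma\ge1$, and hence continuous, by compactness. We have $b(1)=q$. For $\gamma>1$, the bound $|s_a|>s_c$ means that $x_ay_a<1$. This implies $x_a+y_a>2\gamma$, so $b(\gamma)>q\gamma$. Every $b>q$ is thus of the form $b(\gamma)$ with $\gamma>1$. For such a $\gamma$, the maximizers of $F_b$ are exactly the solutions of~\eqref{eq:problem} divided by $b$. This gives the description of the maximizers and the inequality $b^2p^A_ap_a^{\bar A}<1$. Continuity in $b$ follows from uniqueness and compactness.

For the limit $b\to\infty$, we record a slightly stronger fact:
\begin{equation}\label{eq:limit}
\parbox{0.8\textwidth}{if $b_j\to\infty$ and $\max F_{b_j}-F_{b_j}(m_j,m_j')\to0$, then every limit point of $(m_j,m_j')$ is the pair of uniform distributions on some pattern and on its complement.}
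\end{equation}
Indeed, $\max F_b\ge\log(\lfloor q/2\rfloor\lceil q/2\rceil)$ for all $b$. So the two limiting distributions have disjoint supports, and their total entropy is at least this number. Applying~\eqref{eq:limit} to $(p^A,p^{\bar A})$ completes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:stability}}

The vectors $p^A$ are continuous on the compact interval $[(1+\epsilon)q,\infty]$. For parts~(a) and~(b), it therefore suffices to check the strict inequalities, with $c=0$, at each $b$ in this interval. Part~(a) is immediate. For part~(b) and finite $b$,
\[ b\big(\ip{p^A}{p^{A'}}+\ip{p^{\bar A}}{p^{\bar A'}}-2\chi\big)=2F^*-F(p^A,p^{A'})-F(p^{\bar A},p^{\bar A'})>0 .\]
For $b=\infty$ we have $\chi=0$, and at least one of $A\cap A'$ and $\bar A\cap\bar A'$ is non-empty.

We turn to part~(c). Let $(p,p')$ be a maximizer, and put $\delta:=m-p$ and $\delta':=m'-p'$. Define
\[ k_a:=m_a\log(m_a/p_a)-m_a+p_a ,\]
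and define $k'_a$ similarly from $m'$ and $p'$. Note that $k_a\ge(\sqrt{m_a}-\sqrt{p_a})^2\ge\delta_a^2/4$. As $p'=T(p)$ and $p=T(p')$,
\begin{equation}\label{eq:expand}
F^*-F(m,m')=\sum_a\big(k_a+k'_a+b\,\delta_a\delta'_a\big).
\end{equation}

Let $b_0$ be a large constant, and suppose first that $b\le b_0$. Then $p_a,p_a'\ge c$ and $b\sqrt{p_ap'_a}\le1-c$. Also, $k_a=(1+o(1))\delta_a^2/2p_a$ uniformly as $\delta\to0$, and likewise for $k_a'$. So, in a neighborhood of $(p,p')$ of fixed size, the right side of~\eqref{eq:expand} is at least $c\sum_a(k_a+k'_a)$. Outside these neighborhoods, $F^*-F\ge c$ by compactness.

Now let $b>b_0$. By~\eqref{eq:limit}, either $F^*-F(m,m')\ge c$, or there is a maximizer for which $|\delta_a|,|\delta'_a|\le1/4q$ for all $a$. The first case is done, so assume the second. Since $p=T(p')$ and $p'=T(p)$, and both vectors are close to their limits, each color $a$ has $p_a\le e^{-b/q}$ or $p'_a\le e^{-b/q}$. Say that the former holds. We apply Young's inequality $\zeta\delta_a\le k_a+p_a(e^\zeta-1-\zeta)$ with $\zeta=-2b\delta_a'$. For $b_0$ large, this gives
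\[ -b\,\delta_a\delta'_a\le\tfrac12k_a+p_ab^2e^{2b|\delta'_a|}(\delta_a')^2\le\tfrac12k_a+b^2e^{-b/2q}(\delta'_a)^2\le\tfrac12(k_a+k'_a).\]
Thus the right side of~\eqref{eq:expand} is at least $\frac12\sum_a(k_a+k_a')$, and part~(c) follows. \qed

\section{Infinite-volume Gibbs measures}\label{sec:gibbs}

\subsection{Proof of Theorem~\ref{thm:gibbs}}

We define $\Theta$ and $U(z,z')$ on $\Z^d$ as we did on the torus. Under a periodic measure, the ergodic theorem shows that $\rho_{\rm e}$, $\rho_{\rm o}$ and the densities $\phi_A$ of $A$-ordered blocks exist almost surely. If the measure gives probability at most $1/d$ to each $U(z,z')$, then, as in the proof of Theorem~\ref{thm:main},
\begin{equation}\label{eq:dense}
\E\max_A\phi_A\ge\E\sum_A\phi_A^2\ge1-1/d .
\end{equation}
Moreover, $\phi_A\ge1-1/d$ almost surely implies $\Omega_A$.

\smallskip\noindent{\bf Existence.}
Let $\mu_\infty$ be a subsequential limit of $\mu_{\T,\beta}$ as $L\to\infty$. It is a Gibbs measure, and it is invariant under color permutations and under all automorphisms of $\Z^d$. By Lemma~\ref{lem:peierls} it satisfies~\eqref{eq:dense}, so $\mu_\infty(\Omega_A)>0$ for some $A$. Color permutations and odd translations act transitively on the events $\Omega_A$. Hence all of them have positive probability. Each $\Omega_A$ is a tail event invariant under the parity-preserving automorphisms, so $\mu^A:=\mu_\infty(\cdot\,|\,\Omega_A)$ is a Gibbs measure with the required invariance. Its one-site marginals are the expectations of $\rho_{\rm e}$ and $\rho_{\rm o}$. This proves part~(a).

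\smallskip\noindent{\bf Periodic measures.}
Let $\beta<\infty$, and let $\mu'$ be a Gibbs measure invariant under $(2N\Z)^d$ for some $N$. Its ergodic components are Gibbs measures~\cite[Chapter~14]{Geo}, so we may assume that $\mu'$ is ergodic under this group.

Fix $z$ and $z'=z+\ell e_i$ with $\ell\ge1$, and let $N'>\ell$ be a multiple of $N$. Consider the $M^d$ events $U(z+N'j,z'+N'j)$, where $j\in\{1,\dots,M\}^d$. Their squares are disjoint. Let $E_M$ be the event that at least $M^d/d^2$ of them occur. It depends on the colors in a box of side length $O(M)$; here the implicit constants may depend on everything except $M$. Embed this box and its outer boundary in a large torus $\T$. By Lemma~\ref{lem:peierls},
\[ \mu_{\T,\beta}(E_M)\le2^{M^d}(3\theta)^{M^d/d^2}\le e^{-M^d}.\]
Changing the boundary condition of the box changes probabilities by a factor of at most $e^{O(M^{d-1})}$. By the DLR equations, it follows that $\mu'(E_M)\to0$ as $M\to\infty$. The $M^d$ events have the same $\mu'$-probability, so $\mu'(U(z,z'))\le1/d^2$.

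Changing one coordinate at a time, we get $\mu'(U(z,z'))\le1/d$ for all $z,z'$. Thus~\eqref{eq:dense} holds. By ergodicity the $\phi_A$ are constant, so $\mu'(\Omega_A)=1$ for some $A$. This proves part~(b). \qed

\subsection{Proof of Theorem~\ref{thm:unique}}\label{sec:unique}

We now assume that $b\le(1-\epsilon)q$. The plan is to show that a bounded number of heat-bath sweeps brings $m_v$ close to the uniform vector $\mathbf u\in\Sigma$, where $T$ is a contraction. As in the work on trees~\cite{BBBR,WXY}, convexity allows us to handle the averaging over neighbors. We use the convex function
\[ \Phi(m):=\sum_a(m_a-1/q)\log(qm_a),\]
which satisfies $\Phi(m)\ge\|m-\mathbf u\|^2$.

\begin{lemma}\label{lem:contract}
For every strictly positive $m\in\Sigma$, we have $\Phi(T(m))\le(1-\epsilon)\Phi(m)$.
\end{lemma}

\begin{proof}
We first show that, for $y,y'>0$,
\begin{equation}\label{eq:pointwise}
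-2(y-1)(y'-1)\le(y-1)\log y+(y'-1)\log y' .
\end{equation}
We may assume that $y=1+s$ and $y'=1-t$ with $s,t>0$. Young's inequality and a comparison of power series give
\[ st\le(y\log y-s)+(e^t-1-t)\le(y\log y-s)+(y'\log y'+t).\]
The inequality $\log(yy')\le yy'-1$ gives $st\le s-t-\log y-\log y'$. Adding the two bounds proves~\eqref{eq:pointwise}.

Let $m':=T(m)$. As $\log(qm_a')+bm_a$ does not depend on $a$, applying~\eqref{eq:pointwise} with $y=qm_a$ and $y'=qm'_a$ yields
\[ \Phi(m')=-b\ip{m-\mathbf u}{m'-\mathbf u}\le\frac b{2q}\big(\Phi(m)+\Phi(m')\big).\]
Hence $\Phi(m')\le\frac b{2q-b}\Phi(m)\le(1-\epsilon)\Phi(m)$.
\end{proof}

At $\mathbf u$, the derivative of $T$ acts on vectors of sum zero as multiplication by $-b/q$. So there is $\eta=\eta(q,\epsilon)>0$ such that $T$ is $(1-\epsilon/2)$-Lipschitz in the $\ell^1$ norm on $\{m\in\Sigma:\|m-\mathbf u\|\le\eta\}$. It is $C$-Lipschitz on all of $\Sigma$.

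Let $V_j$ be the set of vertices with the same parity as $j$. Given a coloring $f^0$, obtain $f^{j+1}$ from $f^j$ by resampling each $v\in V_{j+1}$ independently from $T(m^j_v)$, where $m^j_v$ is computed from $f^j$. Each step preserves every Gibbs measure. For $j\ge1$ and $v\in V_{j+1}$, the bound~\eqref{eq:hoeffding} shows that
\[ \Big\|m_v^j-\frac1\Delta\sum_{u\in N(v)}T(m_u^{j-1})\Big\|\le d^{-1/4}\]
with conditional probability at least $1-Ce^{-c\sqrt d}$, given the past. The entries of $T(m)$ are at least $e^{-q}/q$, and $\Phi$ is bounded and Lipschitz on the vectors with entries at least $e^{-q}/2q$. Take a union bound over all times up to $j$ and all relevant vertices within distance $j$ of $v$. By convexity, Lemma~\ref{lem:contract} and induction,
\[ \Phi(m_v^j)\le C(1-\epsilon)^j+Cd^{-1/4}\]
with probability at least $1-Cj\Delta^je^{-c\sqrt d}$. Consequently there is $j_0=j_0(q,\epsilon)$ such that, for every fixed $j_1$ and all large $d$,
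\begin{equation}\label{eq:burn}
\Pr\big(\|m_v^j-\mathbf u\|>\eta\,\big|\,f^0\big)\le e^{-d^{1/3}},\qquad j_0\le j\le j_1,\quad v\in V_{j+1}.
\end{equation}

Take any coupling $(f^0,\tilde f^0)$ of two Gibbs measures. Run the dynamics from both colorings, coupling the two updates optimally at each vertex and independently across vertices. Let
\[ \delta_j:=\sup_{v\in V_j}\Pr\big(f^j(v)\ne\tilde f^j(v)\big).\]
Given the past, a disagreement at $v\in V_{j+1}$ has probability $\frac12\|T(m^j_v)-T(\tilde m^j_v)\|_1$. Also, $\E\frac12\|m_v^j-\tilde m^j_v\|_1\le\delta_j$. So $\delta_{j+1}\le C\delta_j$ for all $j$. A disagreement at $v$ at time $j+1$ requires an initial disagreement at one of at most $\Delta^{j+1}$ even vertices. Since~\eqref{eq:burn} holds conditionally on the initial colorings, we get
\[ \delta_{j+1}\le(1-\epsilon/2)\delta_j+2e^{-d^{1/3}}\Delta^{j+1}\delta_0,\qquad j_0\le j\le j_1 .\]
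Choose an even $j_1$ with $C^{j_0}(1-\epsilon/2)^{j_1-j_0}\le1/4$, and then take $d$ large. This gives $\delta_{j_1}\le\delta_0/2$. The pair $(f^{j_1},\tilde f^{j_1})$ is again a coupling of the same two measures, so we may iterate. It follows that the two measures have the same marginal on the even sublattice. By the DLR equations they are equal. \qed

\medskip
Corollary~\ref{cor:critical} follows from Theorems~\ref{thm:gibbs}(a) and~\ref{thm:unique}.

\end{document}
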